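\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Nlc}{Nlc}
\DeclareMathOperator{\ord}{ord}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathbf B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bir}{\dashrightarrow}

\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}

\title[Minimal models for pairs with arbitrary singularities]{On existence of minimal models for pairs with arbitrary singularities}
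\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30}

\begin{document}

\begin{abstract}
We prove that a pseudo-effective pair with arbitrary singularities has a minimal model as soon as it is
log canonical along the diminished base locus of $K_X+B$. This condition is necessary if the model is to be an
isomorphism near the non-lc locus. The same holds for $K_X+B+M$, where $M$ is a positive combination of
Cartier divisors that need only be nef on the diminished base locus. There is also a version for a single
isolated part of that locus. The results hold in every dimension, with real coefficients, and over any
quasi-projective base.
\end{abstract}

\maketitle

\section{Introduction}

We work over the complex numbers. In a pair $(X/Z,B)$ the $\R$-divisor $B$ is effective, but its coefficients and
the singularities of the pair are unrestricted. Section 2 collects the terminology.

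The minimal model conjecture asserts that a pseudo-effective lc pair has a log minimal model. Birkar \cite{B1} proved it
for effective pairs of dimension $d$, assuming the log minimal model program (LMMP) with scaling in dimension $d-1$.
The case of klt pairs with big boundary is due to Birkar--Cascini--Hacon--M$^c$Kernan \cite{BCHM}, and
Lazi\'c--Tsakanikas \cite{LT} reduced the conjecture to smooth varieties. It was settled in 2026: see OpenAI \cite{O}
for projective generalised lc $\Q$-pairs, Hacon--Wang \cite{HW} for K\"ahler klt pairs, and Hu--Huang
\cite[Corollary 1.2]{HH}, with the references there, for lc pairs with real coefficients over a base.

These results assume log canonicity everywhere and, for generalised pairs, a nef part that is nef everywhere.
Yet passing to a minimal model of a divisor $D$ alters $X$ only along the diminished base locus $\BB_-(D/Z)$.
One may therefore ask whether the hypotheses are needed anywhere else. The closest earlier result is due to Hashizume
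\cite{H2}. For $A$ ample, he constructs a good minimal model of a pseudo-effective divisor $K_X+B+A$, provided that its non-nef locus
misses the non-lc locus $\Nlc(X,B)$ and that its restriction to $\Nlc(X,B)$ is semi-ample. Our first result
needs neither an ample summand nor semi-ampleness.

\begin{thm}\label{t-pairs}
Let $(X/Z,B)$ be a pair such that $K_X+B$ is pseudo-effective$/Z$. The following are equivalent:
\begin{enumerate}
\item $(X,B)$ is lc at every point of $\BB_-(K_X+B/Z)$;
\item $K_X+B$ has a minimal model $X\bir Y/Z$ which is an isomorphism on a neighbourhood of $\Nlc(X,B)$.
\end{enumerate}
\end{thm}

For lc pairs condition (1) is empty, and a $\Q$-factorial dlt model of $Y$ is a log minimal model in the sense of \cite{B1}.
The existence statement is a special case of the next theorem, in which $M$ need not even be pseudo-effective.

\begin{thm}\label{t-main}
Let $(X/Z,B)$ be a pair, and let $M=\sum\mu_lM_l$ be a finite sum with real $\mu_l>0$ and Cartier divisors $M_l$.
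Assume that $D=K_X+B+M$ is pseudo-effective$/Z$ and that
\begin{enumerate}
\item $(X,B)$ is lc at every point of $\BB_-(D/Z)$,
\item $M_l\cdot C\ge 0$ for every $l$ and every curve $C/Z$ contained in $\BB_-(D/Z)$.
\end{enumerate}
Then $\BB_-(D/Z)$ is Zariski closed, and $D$ has a minimal model $X\bir Y/Z$ which is an open immersion on $X\setminus\BB_-(D/Z)$.
\end{thm}

In particular, the pullback of $D$ to some resolution has a Zariski decomposition with nef positive part.
The theorem also applies to divisors that are not given in adjoint form.

\begin{cor}\label{c-effective}
Let $(X/Z,0)$ be a klt pair and $D\ge0$ an $\R$-Cartier divisor. If $K_X\cdot C\le 0$ for every curve $C/Z$ contained in
$\BB_-(D/Z)$, then $D$ has a minimal model$/Z$.
\end{cor}

If the hypotheses hold only on an isolated part of the diminished base locus (Definition \ref{d-base}), that part can
still be removed, whatever happens on the rest.

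\begin{thm}\label{t-local}
Let $(X/Z,B)$, $M$ and the pseudo-effective$/Z$ divisor $D$ be as in Theorem \ref{t-main}, but assume
{\rm(1)} and {\rm(2)} only with $\BB_-(D/Z)$ replaced by an isolated part $T$ of it. Then $T$ is Zariski closed, and there is a $D$-negative birational contraction
$X\bir Y/Z$ to a normal variety proper over $Z$ such that
\begin{enumerate}
\item it is an open immersion on $X\setminus T$,
\item every curve $C/Z$ on $Y$ with $D_Y\cdot C<0$ is contained in the image of $\BB_-(D/Z)\setminus T$.
\end{enumerate}
\end{thm}

Neither hypothesis of Theorem \ref{t-main} can be dropped, and the minimal models need not be good
(Remark \ref{r-sharp}). We prove termination only for the LMMP with scaling of an ample divisor.
We do not prove termination of arbitrary sequences of flips; for the case of big klt boundaries see \cite{H3}.

Our termination argument builds on a method for klt pairs with rational boundary, which originates in
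preprints of OpenAI and is presented by Hacon--Wang \cite{HW}. From it we take Theorem \ref{t-ages}, the use of
descending chains of multiplier ideals, and the idea of bounding Cartier indices by showing that certain limits of
discrepancies form a countable set. We add a logarithmic version of the
convergence and countability statements (Lemma \ref{l-limit}), which treats lc centres without special termination
or induction on the dimension. We also add the treatment of real coefficients and of a base, and
the construction of the steps of the program from hypotheses on $\BB_-(D/Z)$ alone (Proposition \ref{p-run}).
The solution of the minimal model conjecture is not used.

\section{Basics}

A \emph{pair} $(X/Z,B)$ consists of a normal variety $X$, a projective morphism to a quasi-projective variety $Z$,
and an $\R$-divisor $B\ge 0$ with $K_X+B$ $\R$-Cartier. The closed set of points where it is not lc is $\Nlc(X,B)$.
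A curve$/Z$ is a complete irreducible curve that maps to a point of $Z$. For other standard notions see \cite{KM}.

We identify an $\R$-Cartier divisor with its pullbacks to higher birational models. Thus divisors on different
models can be added and compared, and $v(D)$ makes sense for a divisorial valuation $v=c\cdot\ord_P$. Such a $v$ is \emph{integral} if $c$ is a positive integer.
Its log discrepancy is $a(v,X,B)=c\cdot a(P,X,B)$. It is \emph{centred over} $z\in Z$ if its centre on $X$ maps to $z$.
A \emph{stratum} of a reduced snc divisor is an irreducible component of an intersection of some of its components.

\begin{defn}\label{d-base}
For an $\R$-Cartier divisor $D$, let $\BB(D/Z)$ be the intersection of the supports of all effective $G\sim_\R D/Z$. With $A$ ample$/Z$, put
$$
\BB_-(D/Z)=\bigcup_{t>0}\BB(D+tA/Z).
$$
A subset $T\subset\BB_-(D/Z)$ is an \emph{isolated part} if, for each $t>0$, the set $T\cap\BB(D+tA/Z)$ is a union of connected components of
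$\BB(D+tA/Z)$. Neither notion depends on $A$.
\end{defn}

\begin{defn}
A birational contraction $X\bir Y/Z$ of normal varieties is \emph{$D$-negative} if the birational transform $D_Y$ is $\R$-Cartier
and $D-D_Y$ is effective, with positive order along every prime divisor of $X$ that is contracted. It is a \emph{minimal model} of $D$
if moreover $Y$ is projective$/Z$ and $D_Y$ is nef$/Z$.
\end{defn}

We run the LMMP with scaling by contracting a whole face at each step, so that $\Q$-factoriality plays no role (cf.\ \cite{K}).

\begin{defn}[Scaled sequence]\label{d-scaled}
Let $(X/Z,B)$ be a pair, let $M=\sum\mu_lM_l$ with $\mu_l>0$ and $M_l$ Cartier, let $D=K_X+B+M$, and let $A$ be an ample$/Z$ Cartier divisor.
Consider a finite or infinite sequence of diagrams
$$
X_i\xrightarrow{\ f_i\ }V_i\xleftarrow{\ f_i^+\ }X_{i+1},\qquad X_0=X,
$$
of projective birational morphisms of normal varieties proper over $Z$, and numbers $\infty=\lambda_0>\lambda_1>\lambda_2>\cdots$, all positive.
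Write $B_i,D_i,A_i$ for the birational transforms on $X_i$, and put $L_i(t)=D_i+tA_i$. Let $T_i\subset X$ be the closed set of points that are carried into
$\Exc f_j$ at some stage $j<i$. We call this a \emph{scaled sequence} if the following hold.
\begin{enumerate}
\item All $D_i$ and $A_i$ are $\R$-Cartier, $f_i$ is not an isomorphism, and $f_i^+$ is small. The divisors $-D_i$ and $D_{i+1}$ are ample$/V_i$, and $L_i(\lambda_{i+1})$ is the
pullback of an $\R$-Cartier divisor on $V_i$.
\item $(X,B)$ is lc at the points of each $T_i$, and each $M_l$ is nef$/Z$ on $T_i$.
\item For $t\in(\lambda_{i+1},\lambda_i)$, the divisor $L_i(t)$ is ample$/Z$ on $\Exc f_i$, and it is nonnegative on each curve$/Z$ that is not contained
in the open subset $X\setminus T_i$ of $X_i$.
\end{enumerate}
\end{defn}

\begin{rem}\label{r-scaled}
(i) Put $\Delta_j=D_j-D_{j+1}$. By the negativity lemma, $\Delta_j$ is effective and exceptional$/X_{j+1}$, and $v(\Delta_j)>0$ exactly when the
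centre of $v$ on $X_j$ lies in $\Exc f_j$. The difference $L_j(t)-L_{j+1}(t)$ is affine in $t$ and vanishes at $\lambda_{j+1}$. Hence
\begin{equation}\label{e-F}
F_i(t):=L_0(t)-L_i(t)=\sum_{j<i}\Big(1-\frac t{\lambda_{j+1}}\Big)\Delta_j .
\end{equation}

(ii) The set $\Nlc(X,B)$ misses $T_i$, so it is also a closed subset of $X_i$. Let $U_i\subset X_i$ be its complement. On the normalised graph of $X\bir X_i$, each curve
contracted over $X_i$ maps into $T_i$, so the $M_l$ are nef over $X_i$. Therefore $U_i$, with boundary $B_i$ and nef part $M$, is a generalised pair
over itself in the sense of \cite{BZ}. Its log discrepancy function is
$$
a_i(v)=a(v,X,B)+\sum_{j<i}v(\Delta_j),
$$
so it is generalised lc.
\end{rem}

We now state the results that we quote. The first is the cone and contraction theorem \cite[Theorem 1.1]{F1}, combined with Kleiman's criterion on $V$.

\begin{thm}\label{t-cont}
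Let $(X/Z,\Theta)$ be a pair and $L$ a nef$/Z$ $\R$-Cartier divisor. Suppose that the face $L^\perp\cap\overline{NE}(X/Z)$ is $(K_X+\Theta)$-negative and meets the
image of $\overline{NE}(\Nlc(X,\Theta)/Z)$ only in $0$. Then there is a contraction $f\colon X\to V/Z$ such that $L\sim_\R f^*L_V$ with $L_V$ ample$/Z$.
\end{thm}

\begin{thm}[{\cite{B2}, \cite{HX}, \cite[Theorem 1.1]{H1}}]\label{t-flip}
Let $(X/V,\Theta)$ be an lc pair, with $X\to V$ birational, $V$ normal and $-(K_X+\Theta)$ ample$/V$. Then there is a small projective birational morphism $X^+\to V$
from a normal variety on which the birational transform of $K_X+\Theta$ is $\R$-Cartier and ample$/V$.
\end{thm}

\begin{thm}[{OpenAI, see \cite[Theorem 4.1]{HW}}]\label{t-ages}
Let $(V_j,o_j)$ be a sequence of Gorenstein klt germs of a fixed dimension at least two. Let $\gamma_j$ be an automorphism of finite order of an affine representative,
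fixing $o_j$, such that the canonical sheaf has a semi-invariant generator. After passing to a subsequence, there are a positive integer $\ell$ and
divisorial valuations $w_j$ centred at $o_j$ such that $a(w_j,V_j,0)$ is bounded, and
$w_j(h)\equiv\ell\theta \pmod \Z$ whenever $h\ne0$ is a rational function with $\gamma_jh=e^{2\pi\sqrt{-1}\theta}h$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.4]{C}; \cite[Theorem 5.6]{HLS} for usual pairs}]\label{t-polytope}
Fix a dimension $d$ and a vector $x=(b_1,\dots,b_m,\mu_1,\dots,\mu_n)$ of positive real numbers. In the smallest rational affine subspace containing $x$, there is a neighbourhood
of $x$ with the following property. Suppose that a generalised pair of dimension $d$ with boundary $\sum b_lB_l$ and nef part $\sum\mu_lM_l$ is generalised lc, where the $B_l$ are effective
integral divisors and the $M_l$ are nef Cartier divisors on a higher model. Then it remains a generalised lc pair when $x$ is replaced by any point of this neighbourhood.
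\end{thm}

The last result is needed only when $\dim Z>0$.

\begin{thm}[{Landi \cite[Theorem 1.1]{L}}]\label{t-lsc}
On an lc pair, the minimal log discrepancy at a closed point is a lower semicontinuous function of the point.
\end{thm}

\section{Proofs}

We first construct the steps of the program.

\begin{prop}\label{p-run}
Under the assumptions of Theorem \ref{t-main}, let $A$ be an ample$/Z$ Cartier divisor. Then there is a scaled sequence such that
$L_i(t)$ is ample$/Z$ for $t\in(\lambda_{i+1},\lambda_i)$, and $T_i\subset\BB(L_0(t)/Z)$ for $t\in(0,\lambda_i)$. Either the sequence is infinite, or it ends with
a variety $X_k$ on which $L_k(t)$ is ample$/Z$ for all $t\in(0,\lambda_k)$.
\end{prop}

\begin{proof}
\emph{Step 1.} Suppose that the sequence has been constructed up to $X_i$, and that $L_i(t)$ is ample$/Z$ for all $t<\lambda_i$ close to $\lambda_i$ (for all $t\gg0$ if $i=0$).
Let $0<t<\lambda_i$ and $0\le G\sim_\R L_0(t)/Z$, and let $G_i$ be the birational transform of $G$ on $X_i$. Then
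\begin{equation}\label{e-G}
G=G_i+F_i(t).
\end{equation}
By (\ref{e-F}) and Remark \ref{r-scaled}(i), this gives $T_i\subset\BB(L_0(t)/Z)\subset\BB_-(D/Z)$. In particular, condition (2) of Definition \ref{d-scaled}
will hold automatically at each stage.

Put $\lambda=\inf\{t>0\mid L_i(t)\text{ is ample}/Z\}$. If $\lambda=0$, we stop. Otherwise fix $t=\lambda/2$ and $t'\in(\lambda,\lambda_i)$, and put
$$
L=L_i(\lambda),\qquad H=L_i(t'),\qquad T=\BB(L_0(t)/Z).
$$
Then $L$ is nef$/Z$ but not ample$/Z$, the divisor $H$ is ample$/Z$, and $L_i(t)=\alpha L-2\beta H$ with $\alpha,\beta>0$.

\emph{Step 2.} Let $\Gamma$ be the normalised graph of $X\bir X_i$. We claim that $M+mL$ is nef$/Z$ on $\Gamma$ for $m\gg0$. Let $C$ be a curve$/Z$ on $\Gamma$.
If $C$ maps into $T$, then $M\cdot C\ge0$ and $L\cdot C\ge0$. If not, choose $G$ as above whose pullback does not contain $C$. We have
$$
L-(\lambda-t)A\sim_\R G-F_i(\lambda)/Z,\qquad 0\le F_i(\lambda)\le F_i(t)\le G.
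$$
Hence $L\cdot C\ge(\lambda-t)A\cdot C$. So it suffices to take $m$ such that $M+m(\lambda-t)A$ is ample$/Z$ on $X$.

Since $\Gamma$ is finite over $X\times_ZX_i$, the divisor $M+mL+tA+\beta H$ is ample$/Z$ on $\Gamma$. Let $K_\Gamma+B_\Gamma$ be the pullback of $K_X+B$.
By Bertini's theorem there is
$$
0\le\Theta_\Gamma\sim_\R M+mL+tA+\beta H/Z
$$
such that $(\Gamma,B_\Gamma+\Theta_\Gamma)$ is sub-lc over $X\setminus\Nlc(X,B)$. Now
$$
K_\Gamma+B_\Gamma-F_i(t)+\Theta_\Gamma\sim_\R L_i(t)+mL+\beta H=(m+\alpha)L-\beta H/Z,
$$
and the right side comes from $X_i$. So the left side is the pullback of its pushforward $K_{X_i}+\Theta$. Here $\Theta\ge B_i\ge0$, because $X\bir X_i$ is a
birational contraction. As $F_i(t)\ge0$, the pair $(X_i,\Theta)$ is lc on $U_i$.

\emph{Step 3.} Let $C$ be a curve$/Z$ on $X_i$ that meets the open subset $X\setminus T$. By (\ref{e-G}) we have $L_i(t)\cdot C\ge0$, that is, $\alpha L\cdot C\ge2\beta H\cdot C$.
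This applies to all curves meeting $X_i\setminus U_i$. Therefore Theorem \ref{t-cont} applies to $(X_i/Z,\Theta)$ and $L$, and gives $f_i\colon X_i\to V_i$.
It contracts no curve meeting $X\setminus T$, so it is birational and $\Exc f_i\subset U_i$. It is not an isomorphism, because $L$ is not ample$/Z$.

Over $V_i$, both $D_i$ and $K_{X_i}+\Theta$ are $\R$-linearly equivalent to negative multiples of $H$. Apply Theorem \ref{t-flip} over the open set $f_i(U_i)$, and glue the result to
$V_i\setminus f_i(\Exc f_i)$. We obtain a small morphism $X_{i+1}\to V_i$ with $D_{i+1}$ ample$/V_i$. Put $\lambda_{i+1}=\lambda$. Then
$$
L_{i+1}(s)=\frac s\lambda L+\Big(1-\frac s\lambda\Big)D_{i+1}
$$
is ample$/Z$ for $s<\lambda$ close to $\lambda$, and the construction can be repeated.
\end{proof}

Termination requires two lemmas. The first restates Theorem \ref{t-ages} in terms of class groups.

\begin{lem}\label{l-ages}
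Let $y_j$ be closed points of $\Q$-factorial klt varieties $Y_j$ of a fixed dimension at least two. Let $\Lambda_j$ be a finite subgroup of the class group of $\OO_{Y_j,y_j}$, and let
$\gamma_j\colon\Lambda_j\to\R/\Z$ be a homomorphism. After passing to a subsequence, there are a positive integer $\ell$ and integral valuations $v_j$ centred at $y_j$
such that $a(v_j,Y_j,0)$ is bounded and
$$
v_j(P)\equiv\ell\gamma_j(P)\pmod\Z
$$
for each Weil divisor $P$ whose class lies in $\Lambda_j$.
\end{lem}

\begin{proof}
As $\R/\Z$ is divisible, we may enlarge $\Lambda_j$ so that it contains $K_{Y_j}$. Write $\Lambda_j$ as a direct sum of cyclic groups, with generators $Q_k$ of orders $n_k$, and write
$n_kQ_k=\operatorname{div}(u_k)$ on an affine neighbourhood of $y_j$. Let $V_j$ be the normalisation of this neighbourhood in the field generated by the roots $u_k^{1/n_k}$.
This is the usual index one cover of $\Lambda_j$. It is \'etale in codimension one and has a single point $o_j$ over $y_j$, and its Galois group is $\operatorname{Hom}(\Lambda_j,\R/\Z)$.
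If the class of $P$ lies in $\Lambda_j$, then near $o_j$ the pullback of $P$ is the divisor of a rational function on which each $\gamma$ acts by $e^{2\pi\sqrt{-1}\gamma(P)}$.
In particular $V_j$ is Gorenstein and klt near $o_j$, with a semi-invariant canonical generator.

Take $w_j$ from Theorem \ref{t-ages}, and let $v_j$ be its restriction to the function field of $Y_j$. It takes integer values, it satisfies the congruence, and $a(v_j,Y_j,0)=a(w_j,V_j,0)$.
\end{proof}

When $\Sigma=0$ and $Z$ is a point, the next lemma corresponds to \cite[Section 3]{HW}. The new difficulty is that $v_j(\Sigma)$, and with it $a(v_j,W,0)$, may be unbounded.

\begin{lem}\label{l-limit}
Let $W$ be a smooth variety of dimension $d$, projective over $Z$, and let $\Sigma$ be a reduced snc divisor on it. Let $\fa_1,\fa_2,\dots$ be nonzero ideal sheaves whose zero loci contain no stratum of $\Sigma$.
Let $m_i$ be positive integers, and put $g_i(v)=v(\fa_i)/m_i$ and $g_\infty=\sup g_i$. Assume that
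\begin{enumerate}
\item $g_1\le g_2\le\cdots$,
\item there is a divisor $H$ on $W$ such that $H-E_i/m_i$ is nef$/Z$ for all $i$, where $E_i$ is the divisor of $\fa_i$ on a log resolution.
\end{enumerate}
Then there is a countable set $\mathcal E\subset\R$ with the following property. Let $z\in Z$ be a closed point, let $i_j\to\infty$, and let $v_j$ be integral valuations centred over $z$ such that
$a(v_j,W,\Sigma)$ and $g_{i_j}(v_j)$ are bounded. Then, along a subsequence, $g_{i_j}(v_j)$ and $g_\infty(v_j)$ converge to the same element of $\mathcal E$.
\end{lem}

\begin{proof}
For fixed $i$, the integers $v_j(\fa_i)$ are bounded. After passing to a diagonal subsequence, $g_i(v_j)$ equals a constant $e_i$ for $j\gg0$. Put $e=\sup e_i$. Then $e$ is finite and
$\liminf g_{i_j}(v_j)\ge e$. We show that $e$ lies in a countable set that does not depend on the $v_j$, and that $\limsup g_\infty(v_j)\le e$ along a subsequence.

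\emph{Step 1.} Fix once and for all a tower of projective birational morphisms $W_n\to W_{n-1}$ of smooth varieties, with reduced snc divisors $\Sigma_n$, starting from $(W_0,\Sigma_0)=(W,\Sigma)$.
We require that $\fa_n\OO_{W_n}$ is invertible, and that $\Sigma_n$ contains its zero locus, the exceptional locus and the preimage of $\Sigma_{n-1}$. For $n'\ge n$,
\begin{equation}\label{e-tower}
a(v,W_n,\Sigma_n)=a(v,W_{n'},\Sigma_{n'})+\sum_{P\subset\Sigma_{n'}}a(P,W_n,\Sigma_n)\,v(P).
\end{equation}
So the nonnegative integers $a(v_j,W_n,\Sigma_n)$ are bounded, and nonincreasing in $n$. We may assume that for each $n$ they are constant for $j\gg0$. These constants stabilise from some $n$ on.
Fix such an $n$.

Let $\rho_n(v)$ be the monomial valuation at the smallest stratum of $\Sigma_n$ containing the centre of $v$ that has the same values as $v$ on the components of $\Sigma_n$
(see \cite{JM}). It is the trivial valuation if there is no such stratum. Fix $n'\ge n$ and let $j\gg0$. The sum in (\ref{e-tower}) vanishes for $v_j$, hence also for $\rho_{n'}(v_j)$.
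Thus $\rho_{n'}(v_j)$ has log discrepancy zero with respect to $(W_n,\Sigma_n)$, so it is monomial at a stratum of $\Sigma_n$, or trivial. Its centre contains that of $v_j$, and it agrees with $v_j$ on
the components of $\Sigma_n$. Therefore it equals $\rho_n(v_j)$. Taking $n'\ge i$, we find that for each $i$
$$
v_j(\fa_i)=\rho_{n'}(v_j)(\fa_i)=\rho_n(v_j)(\fa_i)\qquad\text{for }j\gg0 .
$$

Pass to a subsequence on which the stratum of $\rho_n(v_j)$ is fixed and its weights converge to some $\omega\in(\N\cup\{\infty\})^k$. The value of a monomial valuation on $\fa_i$ is the minimum
of finitely many linear forms in the weights, with nonnegative integer coefficients. So $n$, the stratum and $\omega$ determine all the $e_i$, and hence $e$. There are countably many such triples.
This defines $\mathcal E$.

\emph{Step 2.} We may assume that on each component of $\Sigma$ the values of $v_j$ are either bounded or tend to infinity. Let $\Sigma^\infty=S_1+\dots+S_q$ be the sum of the components of the second kind.
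Let $S=\bigcap S_k$, with $S=W$ if $q=0$, and let $I_S$ be its ideal. Then $v_j(I_S)\to\infty$, and $a(v_j,W,\Sigma^\infty)\le c$ for a constant $c$.

Fix a positive integer $s$. Let $h\colon W'\to W$ be a log resolution of $(W,\Sigma^\infty,\fa_i)$ that is an isomorphism outside the zero locus of $\fa_i$. Let $\Sigma'=\sum S_k'$ be the birational transform of $\Sigma^\infty$.
Then $h$ is an isomorphism at the generic point of each stratum of $\Sigma'$. Consider the adjoint ideal
$$
J_i=h_*\mathcal L,\qquad \mathcal L=\OO_{W'}\big(K_{W'}+\Sigma'-h^*(K_W+\Sigma^\infty)-\lfloor sE_i/m_i\rfloor\big).
$$
Its local sections are the regular functions $f$ such that
$$
v(f)+a(v,W,\Sigma^\infty)>sg_i(v)
$$
for all divisorial $v$ with $a(v,W,\Sigma^\infty)>0$. This is the definition for the divisors on $W'$. It follows for the others because adding the fractional part of $sE_i/m_i$ to $\Sigma'$
gives an lc pair with no new lc places. If $a(v,W,\Sigma^\infty)=0$, then $g_i(v)=0$. Hence $J_1\supset J_2\supset\cdots$, and
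\begin{equation}\label{e-lower}
sg_i(v_j)\le v_j(J_i)+c\qquad\text{for all }i,j.
\end{equation}

We use Kawamata--Viehweg vanishing in the Reid--Fukuda form, where a reduced snc boundary is allowed if the nef and big divisor stays big on each of its strata (see \cite{F2}).
If $q\ge1$, it gives $R^1h_*\mathcal L(-S_1')=0$. So $J_i\OO_{S_1}$ is the analogous ideal for $S_1$, the divisor $(\Sigma^\infty-S_1)|_{S_1}$ and the ideal $\fa_i\OO_{S_1}$.
Repeating this, we see that $J_i\OO_S$ is the multiplier ideal $\mathcal J((\fa_i\OO_S)^{s/m_i})$ on the smooth scheme $S$. By subadditivity \cite{DEL},
$$
(\fa_i\OO_S)^s\subset\mathcal J((\fa_i\OO_S)^s)\subset(J_i\OO_S)^{m_i},
$$
that is, $\fa_i^s\subset J_i^{m_i}+I_S$. Since $v_j(\fa_i)$ is bounded and $v_j(I_S)\to\infty$, for each fixed $i$ we get
\begin{equation}\label{e-upper}
v_j(J_i)\le se_i\le se\qquad\text{for }j\gg0 .
\end{equation}

\emph{Step 3.} We may assume that $Z$ is affine and that $H$ is very ample. For $n>s$, the divisor $nH-sE_i/m_i$ is nef and big over $Z$, both on $W'$ and on the strata of $\Sigma'$.
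Vanishing over $W$ and over $Z$ shows that $J_i\otimes\OO_W(K_W+\Sigma^\infty+nH)$ has no higher cohomology. By Castelnuovo--Mumford regularity,
$J_i\otimes\mathcal N$ is globally generated for all $i$, where $\mathcal N=\OO_W(K_W+\Sigma^\infty+(s+d+1)H)$.

Let $\fm$ be the ideal of $z$, and fix an integer $N>se$. The images of the modules $H^0(J_i\otimes\mathcal N)$ in the finite dimensional space $H^0(\mathcal N)/\fm^NH^0(\mathcal N)$ decrease, so they stabilise.
Thus there is an $i$ such that
$$
J_k+\fm^N\OO_W=J_i+\fm^N\OO_W\qquad\text{for all }k\ge i.
$$
We have $v_j(\fm^N\OO_W)\ge N>se$. So (\ref{e-upper}) shows that, for $j\gg0$, we have $v_j(J_k)=v_j(J_i)\le se$ for all $k\ge i$ simultaneously.
By (\ref{e-lower}), $g_\infty(v_j)\le e+c/s$ for $j\gg0$. As $s$ was arbitrary, the lemma follows.
\end{proof}

\begin{prop}\label{p-term}
Every scaled sequence is finite.
\end{prop}

\begin{proof}
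\emph{Step 1. Reductions.} Suppose that the sequence is infinite, so that $\dim X\ge2$. Let $\lambda=\lim\lambda_i$. Replacing $M$ by $M+\lambda A$ and $\lambda_i$ by $\lambda_i-\lambda$, we may assume that $\lambda_i\to0$.

We use the generalised lc pairs on the $U_i$ from Remark \ref{r-scaled}. Each has finitely many lc centres. The lc centres on $U_{i+1}$ are the transforms of those on $U_i$ that are not contained in $\Exc f_i$.
So there is an $i_0$ such that $\Exc f_i$ contains no lc centre for $i\ge i_0$.

Let $W$ be a common log resolution of $(X,B)$ and $X_{i_0}$, projective over $Z$. Write $D_{i_0}=K_W+B_W+M$ on $W$, and let $\Sigma$ be the sum of the components of $B_W$ with coefficient exactly one.
Call a divisorial valuation \emph{admissible} if its centre on $X$ is not contained in $\Nlc(X,B)$. Its centre on $W$ then lies in no component of $B_W$ with coefficient greater than one.
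Since $(W,\Supp B_W)$ is lc, there is an $\epsilon>0$ such that, for admissible $v$ and $i\ge i_0$,
\begin{equation}\label{e-bound}
a_i(v)=a_{i_0}(v)+\psi_i(v)\ge\epsilon\, a(v,W,\Sigma)+\psi_i(v),
\end{equation}
where $\psi_i(v)=\sum_{i_0\le j<i}v(\Delta_j)$.

Apply Theorem \ref{t-polytope} to the vector $x$ formed by the $\mu_l$ and the coefficients of $B|_{U_0}$. In the neighbourhood it provides, choose a rational simplex with vertices $x^1,\dots,x^p$
that has $x$ in its interior. Write $x=\sum r_kx^k$ with $r_k>0$ and $\sum r_k=1$. The $r_k$ are linearly independent over $\Q$, as otherwise $x$ would lie in a smaller rational affine subspace.
Let $a_i^k$ be the log discrepancy function of the generalised pair on $U_i$ with coefficients $x^k$. For admissible $v$ we then have
\begin{equation}\label{e-decomp}
a_i(v)=\sum_kr_ka_i^k(v),\qquad a_i^k(v)\ge0 .
\end{equation}
For a positive integer $R$, let $\mathcal A_R=\{\sum r_kn_k/R\mid n_k\in\Z_{\ge0}\}$. Its bounded subsets are finite.

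\emph{Step 2. Approximating $\psi_i$ by ideals.} For $i>i_0$ choose $t_i\in(\lambda_{i+1},\lambda_i)$, and put
$$
G_i=L_{i_0}(t_i)-L_i(t_i)=\sum_{i_0\le j<i}\Big(1-\frac{t_i}{\lambda_{j+1}}\Big)\Delta_j .
$$
Let $T_i'\subset W$ be the preimage of the closed set of points of $X_{i_0}$ that are carried into $\Exc f_j$ for some $j$ with $i_0\le j<i$. It lies over $U_{i_0}$, so by the choice of $i_0$ it contains no stratum of $\Sigma$.
Take a smooth model $W'$, projective over $W$ and isomorphic to it outside $T_i'$, that dominates $X_{i_0},\dots,X_i$. On $W'$, the support of $G_i$ is the whole preimage of $T_i'$.

Fix an ample$/Z$ divisor $H_0$ on $W$ such that $H_0-L_{i_0}(t)$ is nef$/Z$ for all $t\in[0,\lambda_1]$. Then $H_0-G_i$ is nef$/Z$. This is clear on curves disjoint from $\Supp G_i$. On the other curves
$L_i(t_i)$ is nonnegative, by Definition \ref{d-scaled}(3).

As $W$ is smooth, $W'$ carries an effective exceptional divisor that is anti-ample over $W$. Add a small multiple of it to $G_i$ and increase the coefficients slightly.
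We get a $\Q$-divisor $G_i'\ge G_i$ with the same support, as close to $G_i$ as we wish, such that $2H_0-G_i'$ is ample$/Z$.
The coefficient of each $\Delta_j$ in $G_i$ is less than one, and less than its coefficient in $G_{i+1}$. So we can arrange that $G_i'\le G_{i+1}$ and $v(G'_i)\le\psi_i(v)$ for all $v$.

For $m_i$ sufficiently divisible, the pushforward $\fa_i\subset\OO_W$ of $\OO_{W'}(-m_iG_i')$ generates that sheaf. These ideals satisfy the assumptions of Lemma \ref{l-limit}. Since $t_i\to0$, we have
\begin{equation}\label{e-sandwich}
g_i\le\psi_i\le\psi_{i+1}\le g_\infty .
\end{equation}
Fix a closed point $z\in Z$. From (\ref{e-bound}), (\ref{e-sandwich}) and the lemma we obtain a countable set $\mathcal E$ with the following property.

\smallskip
$(*)$ \emph{Let $i_j\to\infty$, and let $v_j$ be admissible integral valuations centred over $z$ with $a_{i_j}(v_j)$ bounded. Then, along a subsequence, $\psi_{i_j}(v_j)$ converges to an element of $\mathcal E$ and
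$v_j(\Delta_{i_j})\to0$.}
\smallskip

\emph{Step 3. Bounding denominators.} We claim that there is an $R$ such that $a_i(v)\in\mathcal A_R$ for all $i$ and all admissible integral $v$ centred over $z$.

Cover $U_i$ by finitely many affine open sets, and let $Y_i$ be the disjoint union of $\Q$-factorial generalised dlt models of them \cite[Lemma 4.5]{BZ}. Then $Y_i$ is klt.
Its exceptional divisors have $a_i=0$, so they have $a_i^k=0$ for all $k$. The boundary on $Y_i$ is effective and $M$ is nef over $Y_i$, so the negativity lemma gives
\begin{equation}\label{e-Y}
a_i(v)\le a(v,Y_i,0).
\end{equation}

Let $n$ be a common denominator of the coordinates of all the $x^k$. Let $P_i^k$ be $n$ times the pullback to $Y_i$ of the generalised log canonical divisor with coefficients $x^k$.
Since the exceptional divisors have $a_i^k=0$, this is an integral Weil divisor. Computing on a resolution where the $M_l$ are Cartier, we get
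\begin{equation}\label{e-cong}
na_i^k(v)\equiv-v(P_i^k)\pmod\Z
\end{equation}
for integral $v$. For a closed point $y\in Y_i$, let $\Lambda(y)$ be the finite subgroup of the local class group generated by $P_i^1,\dots,P_i^p$. By (\ref{e-decomp}) and (\ref{e-cong}),
it is enough to bound the order of $\Lambda(y)$ for all $i$ and all $y$ over $z$. For fixed $i$ the order is bounded.
So, if the claim fails, there are $i_j\to\infty$ and points $y_j\in Y_{i_j}$ over $z$ with $|\Lambda(y_j)|\to\infty$.

Evaluation on the generators embeds $\operatorname{Hom}(\Lambda(y_j),\R/\Z)$ in the torus $(\R/\Z)^p$. These subgroups have unbounded order, so they contain nonzero elements tending to $0$.
Along a subsequence, the multiples of these elements approximate every point of a nontrivial one-parameter subgroup, and hence every point of its closure. That closure is a subtorus,
so it contains a circle $\{\tau u\mid\tau\in\R\}$ with $u\in\Z^p\setminus\{0\}$.

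Let $\tau\in\R$ be arbitrary. Choose homomorphisms $\gamma_j\colon\Lambda(y_j)\to\R/\Z$ converging to $\tau u$, and let $\ell$ and $v_j$ be given by Lemma \ref{l-ages}.
By (\ref{e-Y}) and (\ref{e-decomp}), the numbers $a_{i_j}(v_j)$ and $a_{i_j}^k(v_j)$ are bounded, so we may assume that they converge. By (\ref{e-cong}), there are integers $n_k$ such that
$$
n\lim a_{i_j}(v_j)=-\ell\tau\sum_kr_ku_k+\sum_kr_kn_k .
$$
On the other hand, $a_{i_j}(v_j)=a_{i_0}(v_j)+\psi_{i_j}(v_j)$. The first term is bounded and lies in $\mathcal A_{R_0}$, with $R_0$ depending only on $Y_{i_0}$. By $(*)$, the limit therefore
lies in the countable set $\mathcal A_{R_0}+\mathcal E$. Now $\sum r_ku_k\ne0$ by linear independence, and there are countably many choices of $\ell$ and the $n_k$.
So $\tau$ lies in a fixed countable set. This is absurd, and the claim is proved.

\emph{Step 4. Termination over a point.} Let $Z_i\subset Z$ be the image of $\Exc f_i$. We show that $z\in Z_i$ for only finitely many $i$.
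Otherwise, for infinitely many $i$, choose a closed point of $Y_i$ that maps into $\Exc f_i$ and lies over $z$. Apply Lemma \ref{l-ages} with trivial groups, and use (\ref{e-Y}).
Along a subsequence we get integral valuations $v_i$, centred at these points, with $a_i(v_i)$ bounded. The differences
$$
a_{i+1}(v_i)-a_i(v_i)=v_i(\Delta_i)
$$
are positive, and by $(*)$ they tend to zero along a subsequence. But by Step 3 both terms on the left then lie in a finite set. This is a contradiction.

If $Z$ is a point, the proof is complete. In general it remains to exclude infinitely many steps spread over different fibres. For this we adapt Shokurov's argument with cycles \cite{S}.

\emph{Step 5. Minimal log discrepancies.} For an irreducible closed subset $C\subsetneq U_i$, let $\operatorname{mld}_i(C)$ be the minimum of $a_i$ over the prime divisors with centre $C$.
Computing on a log resolution as in \cite{Am}, one sees that for each $i$ this takes finitely many values, and that
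\begin{equation}\label{e-mld}
\operatorname{mld}_i(x)=\operatorname{mld}_i(C)+\dim C\qquad\text{for general closed }x\in C.
\end{equation}

Moreover $\operatorname{mld}_i$ is lower semicontinuous on closed points. To see this, work over an affine open subset of $U_i$, and let $0<t<\lambda_i$. On the normalised graph of $X\bir X_i$ the divisor
$M+tA$ is ample over this subset. As in Step 2 of Proposition \ref{p-run}, a general effective divisor $\R$-linearly equivalent to it defines a usual lc pair, whose log discrepancies are at most
$$
a(v,X,B)+v(F_i(t))\le a_i(v).
$$
Given a closed point $x$, choose the divisor general with respect to a log resolution on which the ideal of $x$ is invertible. The minimal log discrepancy of this pair at $x$ is then that of the function on the left,
and it tends to $\operatorname{mld}_i(x)$ as $t\to0$. So, by Theorem \ref{t-lsc}, $\operatorname{mld}_i$ is a supremum of lower semicontinuous functions.

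\emph{Step 6. Termination over $Z$.} For $i_1\gg0$ the closure $Z^*$ of $\bigcup_{i\ge i_1}Z_i$ does not depend on $i_1$. By Step 4, we can choose $i_1$ such that this union misses some closed point of $Z^*$.
Then the union is not closed. So there is an infinite set $I$ of indices $i\ge i_1$ for which $Z_i$ has an irreducible component $Z_i'$ not contained in $\bigcup_{i_1\le j<i}Z_j$.
The $Z_i'$ are distinct, and $X_i=X_{i_1}$ over a neighbourhood of the generic point of $Z_i'$.

Let $i\in I$. Among the irreducible closed subsets of $\Exc f_i$ with image $Z'_i$, choose $C_i$ with minimal $\operatorname{mld}_i(C_i)$. These numbers are computed on the fixed variety $U_{i_1}$.
After shrinking $I$, we may therefore assume that $a=\operatorname{mld}_i(C_i)$, $k=\dim C_i$ and $e=\dim Z_i'$ do not depend on $i\in I$. For any $j$, let $N_j\subset U_j$ be the closed subset where $\operatorname{mld}_j(x)\le a+k$. Put
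$$
\Phi_i=N_i\cap\Exc f_i,\qquad\Phi_i^+=N_{i+1}\cap(f_i^+)^{-1}(f_i(\Exc f_i)).
$$
By (\ref{e-mld}), $\Phi_i$ contains $C_i$, and its components with image $Z_i'$ have dimension at most $k$. A component $C$ of $\Phi_i^+$ with image $Z_i'$ has $\operatorname{mld}_{i+1}(C)>a$, by Remark \ref{r-scaled}(i)
and the choice of $C_i$. So $\dim C<k$.

Let $\tilde Z\subset Z$ be the intersection of $e$ very general hyperplane sections, and choose $z_i\in\tilde Z\cap Z_i'$ for $i\in I$. These points are distinct, and $z_i$ is a general point of $Z'_i$ that is isolated in
$\tilde Z\cap Z_i$. Let $N$ be the part of $N_{i_1}$ over $\tilde Z$. Let $\Psi_i$ and $\Psi_i^+$ be the fibres of $\Phi_i$ and $\Phi_i^+$ over $z_i$, and put $q=k-e$.
The $\Psi_i$ are disjoint complete subsets of $N$ of dimension $q$, whereas $\dim\Psi_i^+<q$ (so $\Psi_i^+$ is empty if $q=0$). Let $[\Psi_i]\in H_{2q}(N,\R)$ be the sum of the classes of the $q$-dimensional components of $\Psi_i$.
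We show that these classes are linearly independent. This is impossible, because $H_{2q}(N,\R)$ has finite dimension.

Fix $i\in I$. Let $\Psi$ and $\Psi^+$ be the unions of the $\Psi_j$ and of the $\Psi_j^+$, over $j\in I$ with $j<i$. Construct $N^+$ from $N$ by replacing, for each such $j$, the part over a neighbourhood of $z_j$
in $\tilde Z$ with the corresponding part of $N_{j+1}$. Then $N\setminus\Psi=N^+\setminus\Psi^+$. Near $\Psi_j$ and $\Psi_j^+$ both spaces are proper over $V_j$, and these two sets are the preimages of the same compact subset of $V_j$.
Hence
$$
H^{2q}(N,\Psi;\R)\simeq H^{2q}(N^+,\Psi^+;\R).
$$
The transforms of $D+t_iA$ are $\R$-Cartier on all the $X_j$, so they define a class $\xi\in H^2(N^+,\R)$. Since $H^{2q}(\Psi^+,\R)=0$, the class $\xi^q$ lifts to the relative group above.
The image of the lift in $H^{2q}(N,\R)$ vanishes on $[\Psi_j]$ for $j<i$. On $[\Psi_i]$ it takes the value $L_i(t_i)^q\cdot[\Psi_i]$, which is positive by Definition \ref{d-scaled}(3).
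This proves the linear independence, and the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
By Proposition \ref{p-term}, the sequence of Proposition \ref{p-run} ends with some $Y=X_k$. The divisor $D_k$ is nef$/Z$, and $X\bir Y$ is $D$-negative by Remark \ref{r-scaled}(i).
It is an open immersion outside the closed set $T_k\subset\BB_-(D/Z)$.

Let $x\in X\setminus T_k$ and $0<t<\lambda_k$. As $L_k(t)$ is ample$/Z$, there is $0\le G_k\sim_\R L_k(t)/Z$ that avoids $x$. Then $G_k+F_k(t)$ descends to an effective divisor on $X$ that avoids $x$
and is $\R$-linearly equivalent to $L_0(t)$ over $Z$. Hence $\BB_-(D/Z)=T_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-pairs}]
Theorem \ref{t-main} with $M=0$ shows that (1) implies (2). Conversely, let $Y$ be as in (2), put $D=K_X+B$, and let $x\in\Nlc(X,B)$. Let $A$ and $H$ be ample$/Z$ Cartier divisors on $X$ and $Y$ respectively.
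The normalised graph $p\colon\Gamma\to X$ of $X\bir Y$ is an isomorphism over a neighbourhood of $x$, and $p_*\OO_\Gamma(-H)\otimes\OO_X(nA)$ is generated over $Z$ for some $n>0$. So
$x\notin\BB(nA-H/Z)$ on $\Gamma$. For $t>0$,
$$
D+tnA=(D_Y+tH)+t(nA-H)+(D-D_Y).
$$
The first term is semi-ample$/Z$, and the last one is effective and vanishes near $x$. Thus $x\notin\BB_-(D/Z)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-effective}]
Choose $\epsilon>0$ such that $(X,\epsilon D)$ is klt. Apply Theorem \ref{t-main} with $B=\epsilon D$ and $M=-K_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-local}]
\emph{Step 1.} Let $A$ be an ample$/Z$ Cartier divisor. Put $L(t)=D+tA$ and $T(t)=T\cap\BB(L(t)/Z)$. Fix $t>0$, and choose a $\Q$-Cartier $\Q$-divisor $Q$ such that $Q-L(t/2)$ and $L(t)-Q$ are ample$/Z$.
For $m$ sufficiently divisible, the zero locus of the base ideal of $mQ$ over $Z$ lies in $\BB(L(t/2)/Z)$. So this ideal is a product $\fb_1\fb_2$ of ideals with disjoint zero loci, contained in $T(t/2)$ and in
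$\BB_-(D/Z)\setminus T$ respectively.

Let $\tilde X\to X$ be the normalised blow-up of $\fb_2$, with $\fb_2\OO_{\tilde X}=\OO_{\tilde X}(-E)$. Choose a rational $\delta>0$ such that $\tilde A=A-\delta E$ is ample$/Z$. Put
$$
\tilde D=L(t)-\tfrac1mE=(Q-\tfrac1mE)+(L(t)-Q).
$$
Then $\BB(\tilde D/Z)\subset T(t/2)$. Define $\tilde B$ by $K_{\tilde X}+\tilde B=K_X+B+cE$, with $c>0$ so large that $\tilde B\ge0$. Then
$$
\tilde D=K_{\tilde X}+\tilde B+M+tA+(c+\tfrac1m)(-E).
$$
The Cartier divisor $E$ is disjoint from $T$, so the assumptions of Theorem \ref{t-main} hold for $\tilde D$. Propositions \ref{p-run} and \ref{p-term}, applied with a Cartier multiple of $\tilde A$, give a finite sequence
$\tilde X_i$ for the family
\begin{equation}\label{e-tilde}
\tilde D+s\tilde A=L(t+s)-(\tfrac1m+s\delta)E,\qquad s>0.
\end{equation}

All its steps take place over $T(t/2)$, away from $E$. Glue $\tilde X_i\setminus E$ to $X\setminus T(t/2)$, and do the same for the bases of the contractions.
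The resulting varieties $X_i$ and $V_i$ are proper over $Z$, since each is the image of a projective$/Z$ variety under a proper surjection. They form a scaled sequence $\mathcal S_t$ for $D$ and $A$, in which all $\lambda_i$ exceed $t$.
Indeed, conditions (1) and (2) of Definition \ref{d-scaled} can be checked away from $E$. Condition (3) follows from (\ref{e-tilde}), because $E$ is nonnegative on every curve that it does not contain.

\emph{Step 2.} If $t'<t$, then $\mathcal S_t$ is an initial segment of $\mathcal S_{t'}$. To see this, suppose that they agree up to $X_i$. In both constructions, the next step can only contract curves$/Z$ in the complement of the open subset
$X\setminus T(t'/2)$ of $X_i$. These curves miss the centres of both blow-ups. So $\lambda_{i+1}$ is the largest $s<\lambda_i$ for which $L_i(s)$ is trivial on one of these curves, and $f_i$ contracts exactly those on which it is trivial.
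The sequence $\mathcal S_t$ stops if there is no such $s>t$, and $\mathcal S_{t'}$ stops if there is no such $s>t'$. The contracted curves determine $V_i$ and $X_{i+1}$, and the assertion follows.

The union of the $\mathcal S_t$ is thus a scaled sequence. By Proposition \ref{p-term} it ends with some $Y=X_k$, so it equals $\mathcal S_t$ for all small $t$. The map $X\bir Y$ is $D$-negative, and it is an open immersion outside $T_k\subset T$.

For all small $t,s>0$, the transform of (\ref{e-tilde}) on $\tilde X_k$ is ample$/Z$. Hence $L_k(t+s)\cdot C>0$ for each curve $C/Z$ on $Y$ that is not contained in $\BB_-(D/Z)\setminus T$. Letting $t,s\to0$ gives (2).
Finally, suppose that $x\in T\setminus T_k$. As in the proof of Theorem \ref{t-main}, some effective divisor $\R$-linearly equivalent$/Z$ to (\ref{e-tilde}) avoids $x$. Adding the multiple of $E$, we get
$x\notin\BB(L(t+s)/Z)$ for all small $t,s$. This contradicts $x\in\BB_-(D/Z)$. So $T=T_k$ is closed.
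\end{proof}

\begin{rem}\label{r-sharp}
Let $N$ be a big $\R$-divisor on a smooth projective variety $X$. For $m\gg0$ there is $B\ge0$ with $K_X+B\sim_\R mN$. Nakayama \cite[Chapter IV, \S2]{N} constructed such an $N$ that has no Zariski decomposition
on any birational model, and therefore no minimal model. So hypothesis (1) of Theorem \ref{t-main} cannot be dropped, even when $M=0$. Taking $B=0$ and $M=N-K_X$ shows that hypothesis (2) cannot be dropped either.
If instead $N$ is nef and big but not semi-ample, then $\BB_-(K_X+B)$ is empty and the theorem applies, but no minimal model of $K_X+B$ is good.
\end{rem}

\end{document}
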